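\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\barqp}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
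\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\eb}{\overline{\epsilon}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\CNL}{\mathrm{CNL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Automorphy of residually soluble Galois representations\\ of regular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that an irreducible, totally odd, geometric 2-dimensional $p$-adic Galois representation of a totally real field, of regular weight, is automorphic whenever its reduction is automorphic or has soluble image. There is no condition on $p$, on the field, or on the local representations, and no Taylor--Wiles hypothesis. It follows that every such representation is potentially automorphic, whatever its reduction.
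\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to remove the local and residual restrictions from automorphy lifting theorems for $\GL_2$ over a totally real field $F$. Let $p$ be any prime, and consider continuous irreducible representations $\rho:G_F\to\GL_2(\barqp)$ with the following properties.
\begin{enumerate}
\item[(1)] Only finitely many places ramify in $\rho$.
\item[(2)] At each place above $p$, $\rho$ is de Rham, with two distinct Hodge--Tate weights for each embedding.
\item[(3)] The character $\det\rho$ is totally odd.
\end{enumerate}
The conjectures of Fontaine--Mazur and Langlands predict that $\rho$ is automorphic, that is, attached to a regular algebraic cuspidal automorphic representation of $\GL_2(\bA_F)$.

Thorne \cite[Theorem 1.2]{Tho16} proved this when $p$ is odd, the weights are $\{0,1\}$, $\rb$ is irreducible but becomes a sum of two distinct characters over $F(\zeta_p)$, and the quadratic subextension of $F(\zeta_p)/F$ is totally real. Our first result retains only one consequence of these assumptions, the solubility of the image of $\rb$.

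\begin{theorem}\label{thm_soluble}
If $\rho$ satisfies \textup{(1)--(3)} and $\rb$ has soluble image, then $\rho$ is automorphic.
\end{theorem}

In particular the conjecture holds for all residually dihedral representations. We obtain this together with a general lifting theorem.

\begin{theorem}[Theorem \ref{thm_main}]\label{thm_lifting}
Suppose that $\rho$ satisfies \textup{(1)--(3)}, and that $\rb$ either has soluble image or is the reduction of an automorphic Galois representation. Then $\rho$ is automorphic.
\end{theorem}

\begin{corollary}\label{cor_potential}
If $\rho$ satisfies \textup{(1)--(3)}, then it becomes automorphic over a finite Galois totally real extension of $F$.
\end{corollary}

We do not prove the conjecture itself when $\rb$ has insoluble image. What remains is exactly the automorphy of $\rb$, as predicted by Serre's conjecture over $F$.

For $F=\bQ$ the conjecture is now known; see the introduction of \cite{Tho26} for the history, and \cite{OAI} for $p=2$. For general $F$, the closest results are as follows. Kalyanswamy \cite{Kal} weakened the last hypothesis of Thorne's theorem, still with weights $\{0,1\}$. Skinner--Wiles \cite{SW99,SW01} and Allen \cite{All} treated classes of ordinary representations with reducible or dihedral reduction. Pan \cite{Pan} treated non-ordinary residually reducible ones over abelian fields in which $p$ splits. Dotto and Thorne \cite{DT} prove automorphy when $p$ is odd, $\rho$ is ordinary of determinant $\epsilon^{-1}$, and $\rb$ is a sum of characters which remain distinct over $F(\zeta_p)$; they announce the removal of this last distinctness condition. Thorne \cite{Tho26} proves Corollary \ref{cor_potential} for potentially crystalline ordinary representations of weights $\{0,1\}$. In higher non-ordinary weight, Jiang \cite{Jia} obtains cases of parallel weight from a classicality theorem. Dieulefait \cite{Die} proves Theorem \ref{thm_lifting} for $p\geq7$, assuming that $\rho$ is potentially automorphic and that $\rb$ is automorphic and is irreducible and non-dihedral over $F(\zeta_p)$.

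\paragraph*{Methods.} We join $\rho$ to an automorphic representation $\rho_0$ by an irreducible family, first locally and then globally.

At places above $p$, we show that the semi-stable representations of given weights and determinant fall, after finite base change, into at most three connected families. We write down families of period matrices with no Galois action. The density of $\barqp$ in $\BdR$ then lets us perturb them into families of Galois representations.

The local families are defined over a complete local domain $A$. Over a soluble extension of $F$ they can be globalized to any finite order, with image so large that it is irreducible away from the closed point of $\Spec A$. Newton's method continues this approximate family to all orders, at the cost of ramification at a bounded number of Taylor--Wiles places. The precision needed to start depends only on the image, and not on the field. This uniformity is the theme of \cite{Tho26}. The method is also indebted to the relative deformation theory of \cite{FKP}, and to the use of residually degenerate Taylor--Wiles places in \cite{Pan,NT}.

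It remains to propagate automorphy along the family. As in \cite{DT}, we patch Galois groups as well as rings. Our spaces of automorphic forms may have unbounded rank, and we deal with this by a classical property of the Noether different. The starting point is the vanishing of the adjoint Selmer group of $\rho_0$, due to Newton and Thorne \cite{NT}.

\paragraph*{Structure of this paper.} Conventions are fixed in \S\ref{sec_notation}. The local families are constructed in \S\ref{sec_local}, the representation $\rho_0$ in \S\ref{sec_forms}, and the global families in \S\ref{sec_galois}. The patching argument occupies \S\ref{sec_patching}. In \S\ref{sec_main} we construct ordinary automorphic lifts and deduce the results above.

\section{Notation and normalizations}\label{sec_notation}

We use the normalizations of \cite[\S2]{Tho16}. Thus the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and weight 2 corresponds to Hodge--Tate weights $\{0,1\}$. We write $G_v$ for a decomposition group at $v$, and $S_p,S_\infty$ for the sets of $p$-adic and infinite places. The group $G_{F,S}$ allows ramification at $S\cup S_\infty$. The coefficient field $E$ is enlarged when necessary; it has integers $\cO$, uniformizer $\varpi$ and residue field $k$. We call $R\in\CNL_\cO$ \emph{geometrically integral} if it is $\cO$-flat and remains a domain when $E$ is enlarged. This property is preserved by completed tensor products \cite[Lemma 3.3]{BLGHT}.

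We fix $\barqp\cong\mathbb{C}$, and write $r(\pi)$ for the Galois representation attached to a regular algebraic cuspidal $\pi$. It satisfies local-global compatibility at every finite place. We call a 2-dimensional representation over a domain \emph{large} if the Zariski closure of its image contains $\SL_2$. If $\pi$ is not CM, then $r(\pi)$ is large.

A \emph{soluble extension} is a totally real extension which is a tower of cyclic extensions. For large representations, automorphy is insensitive to soluble extension, by Langlands' base change \cite[Lemma 1.3]{BLGHT}. There are soluble extensions with prescribed Galois completions at finitely many finite places, disjoint from any given finite extension \cite[Lemma 4.1.2]{CHT}. We can therefore also ask that they preserve any given topologically finitely generated, virtually pro-$p$ quotient of $G_F$, since such a group has open Frattini subgroup. After a base change, a set of places is replaced without comment by its pre-image.

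Let $K/\bQ_p$ be finite. Let $\fk\subset\cO\llbracket G_K\rrbracket$ be the annihilator of all semi-stable (resp.\ crystalline) representations with weights in a fixed interval. By compactness, a finite module killed by $\fk$ is a module over the image of $\cO\llbracket G_K\rrbracket$ in $\End(V)$, for one such representation $V$. It is therefore a quotient of a lattice in a power of $V$. By the main theorem of \cite{Liu}, a representation over $E$ which is killed by $\fk$ is semi-stable.

\section{Families of semi-stable representations}\label{sec_local}

Let $K/\bQ_p$ be finite. A 2-dimensional de Rham representation of $G_K$ of regular weight is \emph{ordinary} if it has a subcharacter carrying the smaller weight at every embedding. We distinguish three \emph{kinds} of semi-stable representations: Steinberg ($N\neq0$), ordinary crystalline, and non-ordinary crystalline.

\begin{theorem}\label{thm_local}
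Let $\rho_0,\rho_1:G_K\to\GL_2(\cO)$ be semi-stable of the same kind, with the same determinant and the same regular Hodge--Tate weights. After enlarging $E$, the following holds for every sufficiently large finite $L/K$. There is a lifting $G_L\to\GL_2(R)$ of the trivial representation, with $R\in\CNL_\cO$ geometrically integral, which specializes to $\rho_0|_{G_L}$ and to $\rho_1|_{G_L}$, and whose $\barqp$-points are all semi-stable with the given weights and determinant. In the crystalline cases, $R$ can be taken to be a component of the crystalline lifting ring.
\end{theorem}

After twisting by a crystalline character, we assume that the weights are $\{-h_\tau,0\}$, with $h_\tau>0$. Write $\rho\approx\rho'$ if, over some finite $L/K$, these are isomorphic to specializations of a continuous $r:G_L\to\GL_2(\cA)$ with the following properties. The algebra $\cA$ is a connected reduced affinoid algebra. All specializations of $r$ are semi-stable with the given weights and determinant. In the crystalline cases they are all crystalline, and in the Steinberg case they all have the same characteristic polynomial of Frobenius. Gluing affinoids at a point shows that $\approx$ is transitive. Our main task is to prove that $\rho_0\approx\rho_1$. We may enlarge $K$ and $E$ at any stage, and we always do this so that $K=E$ is Galois over $\bQ_p$.

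\subsection{Period data}

Let $K_0\subset K$ be the maximal unramified subfield, of degree $f$. Put $B=B^+_{\max}\otimes_{K_0}E$, with the $E$-linear Frobenius $\varphi=\varphi_p^f$, and put $P_\alpha=B^{\varphi=\alpha}$ for $\alpha\in E^\times$. Let $v$ be the normalized valuation of $E$. We use the following facts about the Fargues--Fontaine curve attached to $E$ and $\mathbb{C}_p^\flat$ \cite[Chapters 2, 6 and 10]{FF}.
\begin{itemize}
\item The Banach space $P_\alpha$ is the space of sections of a line bundle of degree $v(\alpha)$. Taking divisors identifies $(P_\alpha-\{0\})/E^\times$ with the set of effective divisors of that degree.
\item If $0\neq g\in P_\beta$ has divisor $Z$ and $v(\alpha)\geq v(\beta)$, there is an exact sequence
\begin{equation}\label{eqn_fundamental}
0\to P_{\alpha/\beta}\xrightarrow{g}P_\alpha\to\cO_Z\to0.
\end{equation}
\item The field of each closed point is complete and algebraically closed, with the same value group and residue field as $\mathbb{C}_p$.
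\item Each $\tau:E\to\barqp$ gives a point $\infty_\tau$ with completed local ring $\BdR$.
\end{itemize}
Surjections of $E$-Banach spaces split, so (\ref{eqn_fundamental}) remains exact after applying $\hot_E\cA$.

The period of $\det\rho_0$ is an element $\delta\in P_\gamma$, for some $\gamma$, with divisor $\sum h_\tau\infty_\tau$. We put $\cW=\prod_\tau\BdR/t^{h_\tau}$ and $\cW_\cA=\cW\hot_E\cA$.

For $\Phi\in\GL_2(\cA)$ of determinant $\gamma$, let $D$ be the free $\varphi_p$-module over $K_0\otimes_{\bQ_p}\cA$ on whose identity component $\varphi_p^f$ acts by $\Phi^{-1}$. In the Steinberg case $D$ is also given a monodromy operator $N$. Write $B^+_{\mathrm{st}}=B^+_{\max}[u]$, where $u=\log([p^\flat]/p)\in t\BdR$. Setting $u=0$ gives an identification
\[(D\hot B^+_{\mathrm{st}})^{\varphi_p=1,N=0}=\{x\in(B\hot\cA)^2:\varphi(x)=\Phi x\},\]
with inverse $\exp(-uN)$. We write $\iota$ for the natural map from this module to $D\hot_{K_0}\BdR$, and also for its composite with the projection to $\cW_\cA^2$.

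\begin{definition}
A \emph{period datum} over $\cA$ is a module $D$ as above, together with a matrix $\Omega=(x_1,x_2)\in M_2(B\hot\cA)$ satisfying the following conditions: $\varphi(\Omega)=\Phi\Omega$; $\det\Omega\in\cA^\times\delta$; and $\iota(x_1),\iota(x_2)$ span $\cW_\cA w_0$ for a unimodular vector $w_0\in\cW_\cA^2$.
\end{definition}

These conditions do not depend on $N$. A semi-stable representation with our weights and determinant, together with a basis, gives a period datum over $E$ in which $w_0$ is a generator of $\mathrm{Fil}^0D_K$.

\begin{lemma}\label{lem_approx}
Suppose given a period datum over $\cA$. Let $L/K$ be finite, and let $w\in D_L=L\otimes_{K_0}D$ have image in $\cW_\cA^2$ sufficiently close to $w_0$. Then there is a continuous $r:G_L\to\GL_2(\cA)$ of determinant $\det\rho_0$ whose specialization at each point $y$ is semi-stable, with $(\varphi_p,N)$-module $L_0\otimes_{K_0}D_y$ and with $\mathrm{Fil}^0$ generated by $w(y)$.

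Such $L$ and $w$ exist. If the datum arises from a representation $\rho_y$ at finitely many $E$-points $y$, they can be chosen so that $r_y\cong\rho_y|_{G_L}$ at those points.
\end{lemma}
\begin{proof}
Let $H$ be the set of $x\in(D\hot B^+_{\mathrm{st}})[1/t]^{\varphi_p=1,N=0}$ with no pole at any $\infty_\tau$. It is stable under $G_K$. By Cramer's rule, $H$ consists of those $a_1x_1+a_2x_2$ with $a_i\in\delta^{-1}P_\gamma\hot\cA$ which have no pole. This makes $H$ a Banach $\cA$-module. For $w\in\cW_\cA^2$, define $\ell_w:H\to\cW_\cA$ by $\ell_w(x)=w\wedge\iota(x)$.

Lift $w_0$ to part of a basis $w_0,w_1$ modulo $\delta^2$, and write $\iota(x_i)=c_iw_0+\delta e_iw_1$. The condition on $\det\Omega$ says that $c_2e_1-c_1e_2$ is a unit in $\cW_\cA$. The element $a_1x_1+a_2x_2$ lies in $H$ exactly when the polar part of $(a_1,a_2)$ is $\delta^{-1}\lambda(c_2,-c_1)$ for some $\lambda\in\cW_\cA$. Its image under $\ell_{w_0}$ is then $\lambda(c_2e_1-c_1e_2)\,w_0\wedge w_1$. By (\ref{eqn_fundamental}), applied to $\delta$, the map $\ell_{w_0}$ has kernel $\cA x_1\oplus\cA x_2$ and admits a continuous $\cA$-linear section $s$.

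For $w$ close to $w_0$, the map $\ell_ws$ is invertible. So $\ker\ell_w$ is free on the elements $x_i'=x_i-s(\ell_ws)^{-1}\ell_w(x_i)$, which are close to the $x_i$. The element $x_1'\wedge x_2'$ of $P_\gamma\hot\cA$ vanishes in $\cW_\cA$, so it lies in $\cA\delta$. Being close to $x_1\wedge x_2$, it lies in $\cA^\times\delta$.

If $w\in D_L$, then $G_L$ preserves $\ker\ell_w$, and this defines $r$. Its matrix entries are ratios of wedge products, so they are continuous. As $\delta$ is invertible in $B_{\mathrm{st}}\otimes E$, we have $r_y\otimes B_{\mathrm{st}}=D_y\otimes B_{\mathrm{st}}$. The $\BdR$-lattice spanned by $r_y$ is contained in $\BdR w(y)+\delta(D_y\otimes\BdR)$ and has the same determinant, so the two are equal. This identifies the filtration.

Finally, $\barqp$ is dense in $\BdR$ \cite{Col}, so $\bigcup_LD_L$ is dense in $\cW_\cA^2$. At a marked point we have $w_0(y)=\lambda_yw_y$, where $w_y$ generates the filtration of $\rho_y$ and $\lambda_y\in\cW^\times$. Approximate $w_0$ by $w\in D_L$ and $\lambda_y$ by $\lambda_y'\in L\otimes E$. Choose fixed $e_y\in\cA$ equal to 1 at $y$ and 0 at the other marked points, and replace $w$ by $w+\sum_ye_y(\lambda_y'w_y-w(y))$.
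\end{proof}

\subsection{The proof of Theorem \ref{thm_local}}

Let $\beta,\alpha$ be the eigenvalues of $\Phi$ for a representation with our weights, where $v(\beta)\leq v(\alpha)$. Weak admissibility gives $v(\beta)\geq0$, with equality exactly in the ordinary case.

\emph{Step 1: small changes of Frobenius.} Suppose $N=0$, and let $g\in\SL_2(\cO)$ commute with $\Phi$ and be congruent to 1 modulo $p^2$. Choose $z\in W(\overline{\mathbb F}_p)$ with $\varphi(z)=z+1$. Then $(\Phi g^s,\exp(zs\log g)\Omega)$ is a period datum over $E\langle s\rangle$. By Lemma \ref{lem_approx}, we may replace $\Phi$ by $\Phi g$. Enlarging $K$ replaces $\Phi$ by a power, which we can make as divisible as we wish. Using these two operations, we reduce in the ordinary crystalline case to $\Phi=\diag(1,\gamma)$. In the non-ordinary crystalline case we reduce to the case where $\alpha/\beta$ is not a root of unity, passing through a scalar matrix if necessary.

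\emph{Step 2: changing the slopes.} Suppose that the $\rho_i$ are non-ordinary crystalline. Let $\cA$ be the algebra of a closed disc $|X|\leq c<1$ containing both values of $\alpha+\beta$, and put $\Phi=\mat{0}{1}{-\gamma}{X}$. We construct a period datum with this $\Phi$, imitating the passage from Breuil--Kisin modules to isocrystals in \cite{Kis06}.

Let $\mathbb B=W_{\cO}(\cO_{\mathbb C_p}^\flat)\subset B$. For each $\tau$ choose a topologically nilpotent $z_\tau\in\cO^\flat_{\mathbb C_p}$ such that $\varpi-[z_\tau]$ vanishes at $\infty_\tau$. Put
\[\xi=\gamma\prod_\tau(1-[z_\tau]/\varpi)^{h_\tau}\in\mathbb B,\qquad\Psi=\mat{0}{1}{-\xi}{X}.\]
Consider the operator $\varphi^2-X\varphi+\xi$ on $\mathbb B\llbracket X\rrbracket$. Modulo $(\varpi,X)$ it is the separable additive polynomial $y^{q^2}+\overline\xi y$, where $q=p^f$. This is surjective on $\cO^\flat_{\mathbb C_p}$, with kernel of order $q^2$. So the operator has a kernel which is free of rank 2 over $\cO\llbracket X\rrbracket$. A basis $y_1,y_2$ gives a matrix $T=\mat{y_1}{y_2}{\varphi y_1}{\varphi y_2}$ with $\varphi(T)=\Psi T$, whose determinant is non-zero modulo $(\varpi,X)$. In the same way, the solutions of $\varphi(\eta)=\xi\eta$ in $\mathbb B$ form a free $\cO$-module of rank 1. If $\eta$ is a generator, then $\det T\in\cO\llbracket X\rrbracket^\times\eta$.

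The norms of $\varphi^n(\xi)-\gamma$ in $B$ decay doubly exponentially. Hence
\[Y=\lim_n\Phi^{-n}\varphi^{n-1}(\Psi)\cdots\varphi(\Psi)\Psi\]
exists in $M_2(B\hot\cA)$, and $\varphi(Y)\Psi=\Phi Y$. Put $\Omega=YT=\Phi^{-1}\varphi(Y)\Psi T$. Then $\varphi(\Omega)=\Phi\Omega$. Up to $\cA^\times$, $\det\Omega$ is the non-zero element $\eta\prod_{n\geq0}(\varphi^n(\xi)/\gamma)$ of $P_\gamma$. The factor $\xi$ already accounts for all $v(\gamma)=\sum h_\tau$ zeroes of this element. Therefore $\det\Omega\in\cA^\times\delta$, and $\varphi(Y)$ and $T$ are invertible over $\cW_\cA$. The columns of $\Psi$ over $\cW_\cA$ span the line generated by the unimodular vector $(1,X)$. So we have a period datum.

By Lemma \ref{lem_approx}, there are representations $\rho_0'\approx\rho_1'$ with the same $\varphi_p$-modules as $\rho_0$ and $\rho_1$, respectively.

\emph{Step 3: changing the filtration.} In the Steinberg case, the $(\varphi_p,N)$-modules of $\rho_0$ and $\rho_1$ become isomorphic over the unramified quadratic extension. So in all cases it remains to prove that $\rho_0\approx\rho_1$ when both have the same $D$, with $\Phi=\diag(\beta,\alpha)$.

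Apply Lemma \ref{lem_approx} to a constant datum over $E\langle s\rangle$, with $w=w_0+sw'$ and $w'$ small. This lets us assume that the generators of both filtrations have non-zero first coordinate at every embedding. Both period matrices then have the form
\begin{equation}\label{eqn_matrix}
\Omega=\mat{f_1}{f_2}{g_1}{g_2},\qquad f_i\in P_\beta,\quad g_i\in P_\alpha,\quad f_1g_2-f_2g_1=\delta,
\end{equation}
where $f_1,f_2$ have no common zero. After a change of basis they are both non-zero. Any family of matrices (\ref{eqn_matrix}) whose first row is unimodular over $\cW_\cA$ is a period datum, with a unique $w_0$ of the form $(1,\ast)$. Such families can be glued at points. So it suffices to join any two of these matrices by a chain of such families over connected affinoids.

Matrices with the same first row are joined by a line. Next suppose that the first rows are $(f_1,f_2)$ and $(f_1,f_2')$. Put $f_s=(1-s)f_2+sf_2'$, and let $Z$ be the divisor of $f_1$. At a point $y\in Z$, the linear function $f_s(y)$ of $s$ has at most one zero $s_y$, and $s_y\neq0,1$. If $|s_y|\leq1$, then the open disc about $s_y$ of radius $\min(|s_y|,|s_y-1|)$ contains a point algebraic over $E$, by the third fact recalled above. Remove these discs and their Galois conjugates from the closed unit disc. We obtain a connected affinoid, with algebra $\cA$, which contains 0 and 1 and for which $f_s$ is a unit in $\cO_Z\hot\cA$. By (\ref{eqn_fundamental}) there is $g_1\in P_\alpha\hot\cA$ with $f_sg_1=-\delta$ on $Z$, and then $g_2=(\delta+f_sg_1)/f_1$ lies in $P_\alpha\hot\cA$. This family joins the two first rows.

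In general, given first rows $(f_1,f_2)$ and $(f_1',f_2')$, choose $0\neq f''\in P_\beta$ having no zero in common with $f_1f_1'$. Then pass through $(f_1,f'')$ and $(f_1',f'')$. This proves that $\rho_0\approx\rho_1$.

\emph{Step 4: lifting rings.} Let $r$ be a family over $\cA$ joining $\rho_0$ and $\rho_1$. After enlarging $E$, the isomorphisms at the two marked points are given by elements of $\SL_2(E)$. Using elementary matrices we lift this pair to $\SL_2(\cA)$, so we can assume that $r$ specializes exactly to $\rho_0$ and $\rho_1$. For large $L$ we have $r(G_L)\subset1+\varpi M_2(\cA^\circ)$. We obtain a map from $\Spec\cA$ to the generic fibre of Kisin's semi-stable lifting ring \cite{Kis08}, for the trivial representation of $G_L$ and the given weights and determinant.

The map lands in the crystalline locus or, in the Steinberg case, in the closed subscheme on which Frobenius has the given characteristic polynomial. Both are regular. Indeed, deformations of a point to Artinian $E$-algebras correspond to deformations of its filtered module \cite[\S3.3]{Kis08}, and these are unobstructed. (In the Steinberg case Frobenius has fixed distinct eigenvalues, and $N$ ranges over a line.) The image of $\Spec\cA$ is connected, so it lies in one irreducible component. We take $\Spec R$ to be the closure of that component. It is geometrically integral because it has a smooth $E$-point. \qed

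\section{Automorphic forms on definite quaternion algebras}\label{sec_forms}

Let $D$ be a totally definite quaternion algebra over $F$, let $U=\prod U_v\subset(D\otimes\bA_F^\infty)^\times$ be open compact, and let $W$ be an $\cO[U]$-module. We write $S(U,W)$ for the module of functions $f:D^\times\backslash(D\otimes\bA_F^\infty)^\times\to W$ with $f(gu)=u^{-1}f(g)$. It is a finite sum $\bigoplus_gW^{\Gamma_g}$, where $\Gamma_g=U\cap g^{-1}D^\times g$. Our modules $W$ are lattices in algebraic representations of parallel central weight, twisted by smooth characters, or subquotients of such lattices.

We call $U$ \emph{small} if each $\Gamma_g$ is central and acts trivially on $W$. This can be arranged by shrinking $U$ outside any given finite set of places, and $S(U,-)$ is then exact. A subscript $\rb$ denotes localization at the corresponding maximal ideal of the algebra of unramified Hecke operators. To a form $\chi\circ\mathrm{Nrd}$ we attach the representation $\chi\oplus\chi\epsilon^{-1}$.

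\begin{proposition}\label{prop_start}
Let $\rb:G_F\to\GL_2(k)$ be semi-simple, and let $\mu$ be a totally odd de Rham character lifting $\det\rb$. Fix regular Hodge--Tate weights compatible with $\mu$. Let $\Sigma_{\mathrm{st}}$ be a finite set of finite places, and write $S_p-\Sigma_{\mathrm{st}}=\Sigma_{\mathrm o}\sqcup\Sigma_{\mathrm n}$. Suppose that one of the following holds over some soluble extension.
\begin{enumerate}
\item[(a)] $\rb$ is reducible.
\item[(b)] $\rb\cong\overline{r(\pi)}$, with $\pi$ of weight 2 and $r(\pi)$ ordinary at all places above $p$.
\item[(c)] $\rb\cong\overline{r(\pi)}$ for some $\pi$, and $\Sigma_{\mathrm n}=S_p$.
\end{enumerate}
Then over some soluble extension there is a non-CM $\pi_0$ such that $r(\pi_0)$ lifts $\rb$ and has determinant $\mu$ and the given weights. Moreover, $r(\pi_0)$ is semi-stable with $N\neq0$ at $\Sigma_{\mathrm{st}}$, ordinary crystalline at $\Sigma_{\mathrm o}$, non-ordinary crystalline at $\Sigma_{\mathrm n}$, and unramified elsewhere.
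\end{proposition}
\begin{proof}
Choose a non-empty finite set $\Sigma_{\mathrm a}$ of finite places, disjoint from $\Sigma_{\mathrm{st}}\cup S_p$, and put $\Sigma=\Sigma_{\mathrm{st}}\cup\Sigma_{\mathrm o}\cup\Sigma_{\mathrm a}$. A split quadratic extension makes $[F:\bQ]$ and the cardinalities of these sets even whenever we need it.

\emph{Step 1.} We find $\pi_1$ of weight 2, lifting $\rb$, which is an unramified twist of Steinberg at each place of $\Sigma$.

In case (a), the ratio of the two characters is $\eb$ times a totally even character. After base change and twisting we can take $\rb=1\oplus\eb^{-1}$. Let $D$ be ramified at $\Sigma$. Take $U$ small, maximal at $\Sigma$, and Iwahori at a further place $w$ with $q_w\equiv1\bmod p$. Let $W$ be a character of order $p$ of the upper left entry at $w$. The constant function shows that $S(U,W)_{\rb}\otimes k=S(U,k)_{\rb}$ is non-zero. No form of type $W$ factors through the reduced norm, so we get $\pi_1$.

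In the other cases we may assume that $\rb$ is irreducible, and we keep it so. In case (c) we can take $\pi$ of weight 2, by shrinking $U$ at $p$ until it acts trivially on $W\otimes k$. After base change, $\rb$ and $\eb$ are trivial at each $v\in\Sigma$, and $\pi_v$ has Iwahori-fixed vectors. At those $v\in\Sigma$ where $\pi_v$ is unramified, we then have $T_v^2\equiv(1+q_v)^2S_v$; for $v|p$ this uses ordinarity.

We remove these places one at a time, following \cite[Lemma 3.5.3]{Kis09}. Make a quadratic extension in which they are inert and the other places of $\Sigma$ split, and let $D$ be ramified at the latter. Let $v$ be one of the former. Consider the degeneracy map $S(U,\cO)^2\to S(U\cap U_0(v),\cO)$, localized at the residual eigenvalues of $\pi$ for the spherical operators away from $v$, including those in $\Sigma$. Its adjoint is surjective, by Ihara's lemma, which here is just strong approximation and is valid also for $v|p$. The composite of the two maps has determinant $(1+q_v)^2-T_v^2S_v^{-1}$ \cite[Lemma 2]{Tay89}, which is not a unit. So there is a $v$-new form. It still satisfies the congruence at the remaining places, and we conclude by induction.

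\emph{Step 2.} We change the weight and the types at $p$. First make a quadratic extension ramified at $\Sigma_{\mathrm{st}}\cap S_p$. Let $D$ be ramified at $\Sigma_{\mathrm{st}}\cup\Sigma_{\mathrm a}$, and let $U$ be small and maximal at those places. Let $W$ be a lattice in the algebraic representation of the desired weight, twisted as follows.
\begin{itemize}
\item If $v\in\Sigma_{\mathrm{st}}\cap S_p$, the embeddings of $F_v$ come in pairs with the same weights and the same reduction. The standard representation of $U_v$ reduces to two characters $\omega,\omega^{q_v}$. Choosing opposite extreme weights in each pair, we see that the factor of $W\otimes k$ at $v$ has a constituent which factors through the reduced norm. We twist by the inverse of its Teichm\"uller lift.
\item If $v\in\Sigma_{\mathrm n}$, let $U_v$ be the pro-$p$ Iwahori subgroup, and twist by $\mat abcd\mapsto\psi(b+c/\varpi_v)$, for a non-trivial additive character $\psi$ of $k(v)$. Only supercuspidal representations contain this character \cite[\S14]{BH}.
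\item If $v\in\Sigma_{\mathrm o}$, intersect the pro-$p$ Iwahori subgroup with a suitable $U_0(v^n)$, and twist by $\vartheta(a/d)$, where $\vartheta$ is a smooth character of $1+\varpi_v\cO_{F_v}$ with $\vartheta^2\neq1$. An ordinary form of this type is a principal series at $v$.
\end{itemize}
Let $e$ be Hida's ordinary projector at $\Sigma_{\mathrm o}$. The form $\pi_1$ shows that $eS(U,k)_{\rb}\neq0$; at $\Sigma_{\mathrm n}$ we use that a pro-$p$ group has invariants in any non-zero smooth mod $p$ representation. The space $eS(U,W\otimes k)$ does not depend on the weight at $\Sigma_{\mathrm o}$ \cite[\S2.6]{Ger}, and the other factors of $W\otimes k$ have a trivial constituent. So $eS(U,W)_{\rb}\neq0$. This gives a cuspidal $\pi_2$. (Characters can occur only if $S_p\subset\Sigma_{\mathrm{st}}$ and $W$ has rank 1, and then we take a twist of $\pi_1$.) It is not CM, being Steinberg at $\Sigma_{\mathrm a}$.

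\emph{Step 3.} We lower the level by the method of \cite{SWbc}, taking care to avoid CM forms. Enlarge $\Sigma_{\mathrm a}$ to contain all ramified places of $\pi_2$ outside $\Sigma_{\mathrm{st}}\cup S_p$. Let $M$ be the largest power of $p$ with $[F(\zeta_M):F]\leq2$. Make a base change, split at $\Sigma_{\mathrm{st}}\cup S_p$ and not changing $M$, such that for $v\in\Sigma_{\mathrm a}$ we have $q_v\equiv1\bmod p^3M$ and $\pi_{2,v}$ has Iwahori-fixed vectors. Now let $D$ be ramified at $\Sigma_{\mathrm{st}}$. Let $U$ be as before at $p$, Iwahori at $\Sigma_{\mathrm a}$, and maximal elsewhere.

Choose characters $\theta_v$ of $k(v)^\times$ of order $p^3$ for $v\in\Sigma_{\mathrm a}$, and put $\theta=\prod\theta_v(a/d)$. Each $\theta_v$ kills the roots of unity of quadratic extensions of $F$. The ratio of the eigenvalues of an element of $\Gamma_g$ is such a root of unity, so $\theta$ is trivial on each $\Gamma_g$. Thus $eS(U,W)_{\rb}$ and $eS(U,W\otimes\theta)_{\rb}$ have the same reduction modulo $\varpi$, and hence the same rank.

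We claim that CM forms contribute no more to the second space than to the first. Let $\pi$ contribute to the second, and be induced from a character $\chi$ of a CM extension $K/F$. We normalize the choice between $\chi$ and its conjugate using the infinity type at a fixed embedding of $K$. Since $\theta_v^4\neq1$, each $v\in\Sigma_{\mathrm a}$ splits in $K$, and there is a unique $w|v$ with $\chi|_{\cO_{K_w}^\times}=\theta_v$. The character $\prod_v\theta_v(u_w/u_{\overline w})$ of $\widehat\cO_K^\times$ is trivial on $\cO_K^\times$, because $u/\overline u$ is a root of unity for a global unit $u$. For each $K$ and each tuple $(w)$, fix an extension $\nu$ of it to a Hecke character of $p$-power order. The form $\pi'$ induced from $\chi\nu^{-1}$ is unramified at $\Sigma_{\mathrm a}$. It has the same weight, slopes and reduction as $\pi$, and the same inertial types outside $\Sigma_{\mathrm a}$. So it contributes to the first space $2^{\#\Sigma_{\mathrm a}}$ times what $\pi$ contributes to the second. The map $\pi\mapsto(\pi',(w))$ is injective, which proves the claim.

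As $\pi_2$ contributes to the first space, some non-CM $\pi_0$ contributes to the second. It is a principal series at $\Sigma_{\mathrm a}$. At $\Sigma_{\mathrm n}$ it is supercuspidal, so $r(\pi_0)$ is potentially crystalline there with equal slopes. The character $\mu^{-1}\det r(\pi_0)$ is totally even of finite order. A last base change completes the proof.
\end{proof}

\section{Galois theory}\label{sec_galois}

\subsection{Linking data}

Let $S\supset S_p$ be a finite set of finite places of $F$. Put $\cO_0=\cO$, and let $\cO_1$ be either $\cO$ or $k\llbracket T\rrbracket$. Let $\rho_i:G_{F,S}\to\GL_2(\cO_i)$, $i=0,1$, be large representations with the same reduction $\rb$, whose determinants are given by one character $\mu:G_{F,S}\to\cO^\times$.

\begin{definition}
A \emph{linking datum} consists of a geometrically integral $A\in\CNL_\cO$, a surjection $(x_0,x_1):A\to\cO_0\times_k\cO_1$, and continuous homomorphisms $r_v:G_v\to\GL_2(A)$ of determinant $\mu$ for $v\in S\cup S_\infty$, such that $x_i\circ r_v=\rho_i|_{G_v}$.
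\end{definition}

We write $\fm$ for the maximal ideal of $A$, and $I=\ker(x_0,x_1)$. We regard $(\rho_0,\rho_1)$ as a representation over $A/I$. A linking datum restricts to any totally real extension, with the same $A$: at a conjugate decomposition group we conjugate $r_v$ by a lift to $\GL_2(A)$ of the relevant value of $(\rho_0,\rho_1)$. A lifting $r$ of $(\rho_0,\rho_1)$ to $A/I\fm^n$ is \emph{locally correct} if $r|_{G_v}$ is conjugate to $r_v$ under $1+M_2(I)$ for all $v\in S\cup S_\infty$.

For the rest of \S\ref{sec_galois} we fix a linking datum, and assume that $\rb$ and $\eb$ are trivial on $G_v$ for $v\in S$. Let $\cG$ be the group of $g\in\GL_2(A)$ such that $(x_0(g),x_1(g),\det g)$ lies in $(\rho_0,\rho_1,\mu)(G_F)$.

\begin{lemma}\label{lem_span}
There is $j\geq1$ such that the $A$-span of the third derived subgroup of $\cG$ contains $\fm^jM_2(A)$.
\end{lemma}
\begin{proof}
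It is enough to show that $\cG$ is large modulo each prime $\mathfrak p\neq\fm$. For then the quotient of $M_2(A)$ by the span is supported at $\fm$, by Burnside's theorem. If $I\subset\mathfrak p$, largeness is our hypothesis on $\rho_0,\rho_1$. Otherwise $I$ has infinite image in $A/\mathfrak p$, and $\cG$ contains the upper and lower unipotent matrices with entry in $I$.
\end{proof}

\subsection{Lifting to finite order}

\begin{proposition}\label{prop_finite}
For each $n\geq0$ there are an $S$-split soluble extension $F'/F$ and a locally correct lifting $r:G_{F',S}\to\GL_2(A/I\fm^n)$ of determinant $\mu$, whose image is the image of $\cG$.
\end{proposition}
\begin{proof}
We show by induction on $n$ that we can even arrange for $(r,\mu)$ to have the same image as $(\mathrm{id},\det)$ on $\cG$. The case $n=0$ is trivial. All base changes below are $S$-split and preserve the image already constructed.

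Given $r$ modulo $I\fm^n$, let $M=\ad^0\rb\otimes_kI\fm^n/I\fm^{n+1}$, with Cartier dual $M^*$. The obstruction to lifting $r$ with determinant $\mu$ lies in $H^2(F,M)$. It is locally trivial at $S\cup S_\infty$, and after a base change it is locally trivial everywhere. Now let $F'/F$ have degree divisible by $p$ and be disjoint from $F(M^*)$. By Chebotarev's theorem, a locally trivial class in $H^1(F',M^*)$ is inflated from $\Gal(F'(M^*)/F')=\Gal(F(M^*)/F)$. It is therefore a restriction from $F$, and has zero corestriction. By Poitou--Tate duality, the obstruction dies over $F'$. So we can assume that a lift exists.

Let $T$ be a finite set of places whose decomposition groups in $\Gal(F(M^*)/F)$ are cyclic. A class in $H^1(F,M^*)$ which is locally trivial outside $T$ is inflated from this Galois group and is trivial on its cyclic subgroups. It is therefore trivial at $T$ as well. By duality again, $H^1(F,M)\to\bigoplus_{v\in T}H^1(F_v,M)$ is surjective.

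Take for $T$ the union of $S\cup S_\infty$ with one further place for each element of $M$, at which the lift is unramified and $\rb,\eb$ are trivial. Twisting by a cocycle, we make the lift locally correct, and make a generator of tame inertia at each further place map to the corresponding element of $1+M$. The image is now as required. A last base change removes the ramification outside $S$, which is finite.
\end{proof}

\subsection{The existence of auxiliary primes}

\begin{lemma}\label{lem_artin_rees}
There is $b_0$ such that, for all $b\geq b_0$ and all finite $A$-modules $V$ killed by $\fm^j$, the restriction map $\Ext^1_A(I\fm^b,V)\to\Ext^1_A(I\fm^{b+j},V)$ is zero.
\end{lemma}
\begin{proof}
This is a standard consequence of the Artin--Rees lemma. By d\'evissage and duality, it suffices to show that $\Tor_1(I\fm^{b+1},k)\to\Tor_1(I\fm^b,k)$ is zero for large $b$. Let $L_\bullet$ be a resolution of $k$ by finite free modules, and $Z=\ker(L_1\to L_0)$. The 1-cycles of $I\fm^b\otimes L_\bullet$ form the module $Z_b=Z\cap I\fm^bL_1$. For large $b$ we have $Z_{b+1}=\fm Z_b$, and $\fm$ kills $\Tor_1(-,k)$.
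\end{proof}

Put $\kappa=4j$ and $n=b_0+2\kappa+1$. Apply Proposition \ref{prop_finite} with this $n$, and rename $F'$ as $F$. We may now enlarge $S$ arbitrarily, taking $r_v$ at a new place to be any unramified lift of $r|_{G_v}$ of determinant $\mu$. (The triviality of $\rb$ at $S$ is not used again.) We do this so that the $S$-class group is trivial. For $v\nmid p$, we write $\phi_v\in G_v$ for a Frobenius lift and $\sigma_v$ for a generator of tame inertia.

\begin{proposition}\label{prop_newton}
There are $h_1,\dots,h_q\in G_{F,S}$ such that each $\rho_i(h_l)$ has distinct eigenvalues, and for each $N\geq n$ there are a set $Q_N=\{v_1,\dots,v_q\}$ of places outside $S$ and a locally correct lifting $r_N:G_{F,S\cup Q_N}\to\GL_2(A/I\fm^N)$, with the following properties.
\begin{enumerate}
\item For $v\in Q_N$, we have $q_v\equiv1\bmod p^N$, and every $S$-unit is a $p^N$-th power in $k(v)$. Moreover, $\phi_{v_l}\to h_l$ in $G_{F,S}$ as $N\to\infty$.
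\item We have $r_N\equiv r\bmod I\fm^{n-\kappa}$.
\item For $v\in Q_N$, we have $r_N(\sigma_v)=a_v+b_vr_N(\phi_v)$ with $a_v-1,b_v\in I\fm^{n-\kappa}$.
\end{enumerate}
\end{proposition}

We first prove a lemma. Let $B=A/\fm^{\kappa+1}$, with Pontryagin dual $B^\vee$. The group $G=G_{F,S}$ acts on $M_2(B^\vee)$ by conjugation through $r$. Let $\cP$ be the quotient of $M_2(B^\vee)(1)$ by the scalars. Let $H\subset G$ be the subgroup fixing all $p$-power roots of all $S$-units. The quotient $G/H$ is metabelian. So by Lemma \ref{lem_span} and Nakayama's lemma, the span of $r([H,H])$ contains $\fm^jM_2(B)$.

\begin{lemma}\label{lem_trace}
The module $\cP^H$ is killed by $\fm^j$. If $c\in Z^1(G,M_2(B^\vee)(1))$ satisfies $\tr(c(h)r(h))=0$ for all $h\in H$, then its class in $H^1(G,\cP)$ is killed by $\fm^{3j}$.
\end{lemma}
\begin{proof}
If $m$ represents an element of $\cP^H$, then $h\mapsto r(h)mr(h)^{-1}-m$ is a homomorphism to the scalars. So $m$ commutes with $r([H,H])$, and $\fm^jm$ is scalar.

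Extend $\partial(h)=c(h)r(h)$ linearly to a derivation $\partial:B[H]\to M_2(B^\vee)$. It has trace zero. If $r(x)=0$, then $\tr(\partial(x)r(y))=\tr\partial(xy)=0$ for all $y$, so $\fm^j\partial(x)=0$. Given $z\in\fm^j$, choose $e_i\in B[H]$ with $r(e_i)=zE_{i1}$, and put $m=\sum_i\partial(e_i)E_{1i}$. The element $he_i-\sum_lr(h)_{li}e_l$ lies in $\ker r$. Apply $\partial$ to it, multiply on the right by $E_{1i}$, and sum over $i$. We find that $z\partial(h)+r(h)m-mr(h)$ is killed by $\fm^j$. Thus $\fm^{2j}$ kills the class of $c|_H$. The lemma follows by inflation-restriction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_newton}]
The group $Z^1(G,M_2(B^\vee)(1))$ is finite. Choose a finite quotient of $G$ through which $r\bmod\fm^{\kappa+1}$, the Galois action, and all these cocycles factor. Choose $h_1,\dots,h_q\in H$ representing the image of $H$ in this quotient. As the $\rho_i$ are large, the elements of $H$ at which either has a repeated eigenvalue form a nowhere dense set, and we choose the $h_l$ outside it.

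Fix $N$, and take $N'\geq N$ such that $p^{N'}$ kills both $B$ and the group $1+M_2(I/I\fm^{N+\kappa+1})$. Choose $Q=Q_N$ by Chebotarev's theorem, with $\phi_{v_l}$ so close to $h_l$ that they agree in our finite quotient and (1) holds with $N'$ in place of $N$. We construct liftings $r_a$ modulo $I\fm^a$ for $n\leq a\leq N$, locally correct and satisfying (2) and (3), starting from $r$. We will have $r_{a+1}\equiv r_a\bmod I\fm^{a-\kappa}$.

We recall the obstruction theory. Let $T=S\cup S_\infty\cup Q$. Suppose given a square-zero extension of rings with finite kernel $\fn$, a representation of $G_{F,S\cup Q}$ over the quotient, and lifts of its restrictions to $G_v$ for all $v\in T$. The obstruction to finding a global lift which is locally $(1+M_2(\fn))$-conjugate to these lies in $H^2_c(G_{F,S\cup Q},M_2(\fn))$. By Poitou--Tate duality \cite[Chapter 5]{Nek}, it is a functional on $H^1(G_{F,S\cup Q},M_2(\fn^\vee)(1))$. It is functorial in $\fn$. Changing the lift at $v$ by a cocycle changes the functional by the local Tate pairing with that cocycle.

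Given $r_a$, choose local lifts to $A/I\fm^{a+\kappa+1}$. At $S\cup S_\infty$ take conjugates of $r_v$. At $v\in Q$ lift $r_a(\phi_v)$, $a_v$ and $b_v$ arbitrarily, and define the image of $\sigma_v$ by the formula in (3). This is a representation, since the two matrices commute and the second has order dividing $q_v-1$. Consider the $B$-modules and the natural map
\[\fb=I\fm^a/I\fm^{a+\kappa+1}\longrightarrow\fa=I\fm^{a-\kappa}/I\fm^{a+1}.\]
We obtain an obstruction $o_\fb$. Its image $o_\fa$ is the obstruction to lifting $r_a\bmod I\fm^{a-\kappa}$ to $A/I\fm^{a+1}$.

The functional $o_\fb$ vanishes on scalar classes, that is, on the image of $H^1(G,\fb^\vee(1))$. Indeed, on these it is the obstruction to lifting $\mu^{-1}\det r_a$. By class field theory, our choices of $S$ and $Q$ imply the following. A character of exponent $p^{N'}$ which is trivial at $S\cup S_\infty$ and unramified outside $Q$ is determined by its values on the $\sigma_v$, and these values are arbitrary. So $\mu^{-1}\det r_a$ has a global lift which agrees with the local lifts, up to unramified characters at $Q$. These pair trivially with unramified classes.

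In the lifting problem for $\fa$, we may alter the lift at $v\in Q$ by any cocycle $\xi$ with $\xi(\phi_v)$ arbitrary and $\xi(\sigma_v)\in\fa+\fa\, r(\phi_v)$. This preserves (3), because $b_v\fa=0$. It therefore suffices to show that $o_\fa$ vanishes on every class $c$ orthogonal to all such $\xi$. Such a class is unramified at $Q$, and satisfies $\tr(c(\phi_v)r(\phi_v))=0$ for $v\in Q$.

Since $\fa^\vee=\Hom_A(\fa,B^\vee)$, we can view a cocycle representing $c$ as an $A$-linear map $z\mapsto c_z$ from $I\fm^{a-\kappa}$ to $Z^1(G,M_2(B^\vee)(1))$. By the choice of the $h_l$, each $c_z$ satisfies the hypothesis of Lemma \ref{lem_trace}. So for $z\in I\fm^{a-j}$, the image of $c_z$ in $Z^1(G,\cP)$ is a coboundary. This gives an $A$-linear map $I\fm^{a-j}\to\cP/\cP^G$. By Lemma \ref{lem_artin_rees}, its restriction to $I\fm^a$ lifts to an element of $\Hom_A(I\fm^a,\cP)=\Hom_A(\fb,\cP)$. This says that the image of $c$ in $H^1(G,M_2(\fb^\vee)(1))$ vanishes modulo scalars, so it is a scalar class. Hence $o_\fa(c)=0$, and $r_{a+1}$ exists.
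\end{proof}

\section{Patching}\label{sec_patching}

In this section we prove the following result.

\begin{theorem}\label{thm_linked}
Let $\rho_0,\rho_1$ be as in \S\ref{sec_galois}, with $\rho_0=r(\pi_0)$ automorphic. Suppose that they admit a linking datum such that, for $v|p$, all $\barqp$-points of $r_v$ are semi-stable with the weights of $\rho_0$. Then $\cO_1=\cO$, and $\rho_1$ is automorphic.
\end{theorem}

\subsection{A lemma on supports}

Let $\Lambda=\cO\llbracket s_1,\dots,s_m\rrbracket$ and $P=\Lambda\llbracket y_1,\dots,y_g\rrbracket$. For ideals of $P$, we write $\fa_N\to\fa$ if for each $n$ we have $\fa_N+\fm_P^n=\fa+\fm_P^n$ for all large $N$. Every sequence of ideals has a convergent subsequence. A \emph{point} of a complete local $\cO$-algebra will mean a local homomorphism to the ring of integers $\cO'$ of a finite extension of $E$.

\begin{lemma}\label{lem_support}
Suppose that $\fa_N\to\fa$, and let $M_N$ be a $P/\fa_N$-module which is finite free over $\Lambda/(\Lambda\cap\fa_N)$. Let $P/\fa\to A'\to\cO$ be morphisms in $\CNL_\cO$, with $A'$ a domain and with composite $x$. Assume the following.
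\begin{enumerate}
\item $x$ is a limit of homomorphisms $x_N:P/\fa_N\to\cO$ with $M_N\otimes_{P,x_N}E\neq0$.
\item Every continuous $\Lambda$-linear derivation $P/\fa\to E$ at $x$ is zero.
\end{enumerate}
Then, after passing to a subsequence, there is a non-zero $J\in A'$ with the following property. For each point $y:A'\to\cO'$ with $y(J)\neq0$, no power of $p$ kills $M_N\otimes_{P,y}\cO'$ for infinitely many $N$.
\end{lemma}
\begin{proof}
By (2) there are $f_1,\dots,f_g\in\fa$ such that $J=\det(\partial f_i/\partial y_l)$ satisfies $x(J)\neq0$. Choose $f_{i,N}\in\fa_N$ converging to $f_i$, with Jacobians $J_N\to J$. Write
\[f_{i,N}(y)-f_{i,N}(y')=\sum_lf_{il}(y,y')(y_l-y_l'),\qquad\vartheta=\det(f_{il}).\]
Let $R=P/\fa_N$. The ring $\Lambda\llbracket y,y'\rrbracket$ acts on the finite free $R$-module $R\otimes_\Lambda M_N$, with $y$ acting on the left factor and $y'$ on the right. Each $(y_l-y_l')\vartheta$ acts as zero. So $\alpha(m)=\vartheta(1\otimes m)$ is $R$-linear. If $\beta:R\otimes_\Lambda M_N\to M_N$ is multiplication, then $\beta\alpha=J_N$. The matrix $e=\alpha\beta$ therefore satisfies
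\[e^2=J_Ne,\qquad\beta e\alpha=J_N^2.\]

Let $\fc_N\supset\fa_N$ be the ideal generated by the entries of $e$, and pass to a subsequence with $\fc_N\to\fc$. The second identity and (1) give $x_N(J_N)^2\in x_N(\fc_N)$. Hence $x(J)^2\in x(\fc)$, and $\fc A'\neq0$. The first identity gives $J\fc\subset\fc^2+\fa$. Since $\fc A'$ is a faithful finite $A'$-module, the Cayley--Hamilton theorem shows that $\fc A'$ contains a power of $J$. Thus $y(\fc)\neq0$ if $y(J)\neq0$.

If $p^c$ kills $M_N\otimes_{P,y}\cO'$, then $p^cy(\fc_N)\subset y(\fa_N)\cO'$, because $e$ factors through $M_N$. If this held for infinitely many $N$, we would get $y(\fc)=0$.
\end{proof}

\subsection{Patching along a family}\label{sec_along}

We take up the hypotheses of Theorem \ref{thm_linked}. After a base change, $[F:\bQ]$ is even and $\rb,\eb$ are trivial at $S$. We then make the $S$-split base change of \S\ref{sec_galois}. Let $D$ be split at all finite places, and let $W$ be the coefficient lattice of $\pi_0$. Choose a small $U$, Iwahori at $p$, with $\pi_0^U\neq0$. Enlarge $S$ so that $U$ is maximal outside $S$, and take $Q_N$ and $r_N$ from Proposition \ref{prop_newton}. We abbreviate $\phi_{v_l},\sigma_{v_l}$ to $\phi_l,\sigma_l$. We pass to subsequences and re-index freely. We take $E$ to contain the eigenvalues of the $\rho_0(h_l)$ and the Hecke eigenvalues on $S(U,W)$.

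Let $\Gamma_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\rb)$ unramified outside $S\cup S_\infty\cup Q_N$. Define $\Gamma$ in the same way, without $Q_N$. Choose finitely many $\gamma_i\in G_F$ which topologically generate $\Gamma$ and include topological generators of each $G_v$, $v|p$. Let $\fF$ be the free profinite group on symbols $\gamma_i,\sigma_l$. By the Frattini argument it surjects onto $\Gamma_N$, with kernel $K_N$, say. The composite $\fF\to\Gamma$ does not depend on $N$, and its kernel is the product of $K_N$ with the closed normal subgroup generated by the $\sigma_l$. Choose pre-images of the $\phi_l$ in $\fF$. We may assume that they converge, and we call the limits $\phi_l^\infty$.

\emph{The Galois side.} We may assume that the values of $r_N$ on the generators and on $\phi_l$, and the elements $a_{v_l},b_{v_l}$, converge in $A$ and agree with their limits modulo $\fm^N$. Let $a_l,b_l$ be the limits of the latter. Let $A'$ be the domain, finite over $A$, obtained by adjoining the eigenvalues $X_l,Y_l$ of $\lim r_N(\phi_l)$. Extend $x_0$ to a map $A'\to\cO$, and $x_1$ to a map from $A'$ to a discrete valuation ring finite over $\cO_1$. Put $\delta_l=a_l+b_lX_l$ and $\delta_l'=a_l+b_lY_l$; both $x_0$ and $x_1$ send these to 1. Over $A'/\fm_{A'}^N$, the trace $t$ and determinant of $r_N$ satisfy
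\begin{equation}\label{eqn_relations}
\begin{aligned}
t(\phi_l)&=X_l+Y_l,&\det(\phi_l)&=X_lY_l,\\
t(\sigma_l)&=\delta_l+\delta_l',&t(\sigma_l\phi_l)&=\delta_lX_l+\delta_l'Y_l.
\end{aligned}
\end{equation}

\emph{The automorphic side.} Let $U_0(Q_N)\subset U$ be Iwahori at $Q_N$. Let $U_1(Q_N)$ be the kernel of the map from $U_0(Q_N)$ to $\Delta_N=\prod_{v\in Q_N}(k(v)^\times\otimes\bZ/p^N)^2$ given by the diagonal entries. Global units have trivial image in $\Delta_N$. Hence $S(U_1(Q_N),W)_{\rb}$ is free over $\cO[\Delta_N]$, with coinvariants $S(U_0(Q_N),W)_{\rb}$.

Its Hecke algebra carries a pseudo-representation $(t,\det)$ of $\Gamma_N$. By local-global compatibility, (\ref{eqn_relations}) holds for commuting operators $X_l,Y_l,\delta_l,\delta_l'$. Here $X_l$ is the operator $\mathbf U_{v_l}$, and $\delta_l,\delta_l'$ are diamond operators generating $\Delta_N$. The form $\pi_0$ gives a system of eigenvalues $x_N$ with $\delta_l=\delta_l'=1$, and we choose it so that $x_N(X_l)\to x_0(X_l)$. Let $M_N$ be the localization of $S(U_1(Q_N),W)_{\rb}$ at the reduction of $x_N$. It is still free over $\cO[\Delta_N]$.

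\emph{The limit.} By the Fricke identities, the trace of any word in the generators of $\fF$ is an integral polynomial in finitely many traces and in the determinants of the generators and their inverses. Let $\Lambda$ have variables $s$ corresponding to $\delta_l-1$ and $\delta_l'-1$. Let $P$ have further variables corresponding to these finitely many traces and determinants and to $X_l,Y_l$, each minus the Teichm\"uller lift of its residue. We have a map $P\to A'$, and we put
\[\fa_N=\ker\big(P\to\End(M_N)\times A'/\fm_{A'}^N\big).\]
Then $\Lambda/(\Lambda\cap\fa_N)=\cO[\Delta_N]$, and $P/\fa_N$ carries a continuous pseudo-representation $t_N$ of $\Gamma_N$. We may assume that $\fa_N\to\fa$. The $t_N$ then converge to a continuous pseudo-representation $t:\fF\to P/\fa$, which modulo any $\fm_P^n$ equals $t_N$ for all large $N$. It satisfies (\ref{eqn_relations}), with $\phi_l^\infty$ in place of $\phi_l$.

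\begin{proposition}\label{prop_support}
These data satisfy the hypotheses, and hence the conclusion, of Lemma \ref{lem_support}.
\end{proposition}
\begin{proof}
Only (2) needs proof. As $\rho_0$ is absolutely irreducible, a derivation gives a continuous deformation $\widetilde\rho:\fF\to\GL_2(E[\varepsilon])$ of $\rho_0$, with trace induced by $t$. Its image spans the matrix algebra. So if $z\in\cO\llbracket\fF\rrbracket$ satisfies $t(zg)=0$ for all $g$, then $\widetilde\rho(z)=0$. In particular, $\widetilde\rho$ kills every limit point of a sequence of elements $k_N\in K_N$.

The commutator of $\sigma_l$ and $\phi_l^\infty$ is such a limit point, because $\sigma_l$ has pro-$p$ order in $\Gamma_N$ and $q_{v_l}\to1$ in $\bZ_p$. So $\widetilde\rho(\sigma_l)$ lies in the \'etale algebra generated by $\widetilde\rho(\phi_l^\infty)$. Since the derivation is $\Lambda$-linear, (\ref{eqn_relations}) gives $\widetilde\rho(\sigma_l)=1$. By compactness, every element of $\ker(\fF\to\Gamma)$ is the product of a limit point as above and an element of the closed normal subgroup generated by the $\sigma_l$. Thus $\widetilde\rho$ factors through $\Gamma$.

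For $v|p$, let $\fk\subset\cO\llbracket G_v\rrbracket$ be the ideal of \S\ref{sec_notation}, for an interval containing the weights of $\rho_0$. It kills the automorphic representations contributing to $M_N$. It also kills $r_v$, since $A$ is reduced and $\cO$-flat. Therefore $t_N(\fk g)=0$ for all $N$ and $g$, so $\fk$ kills $\widetilde\rho$. Hence $\widetilde\rho|_{G_v}$ is semi-stable.

So $\widetilde\rho$ defines a class in $H^1_g(F,\ad\rho_0)$. This group equals $H^1_f(F,\ad\rho_0)$, because every local component of $\pi_0$ is generic. Newton and Thorne \cite[Theorem B]{NT} prove that $H^1_f(F,\ad^0r(\pi))=0$ for every prime $p$ and every non-CM regular algebraic cuspidal $\pi$ on $\GL_2$ over a totally real field. Also $H^1_f(F,E)=0$, by finiteness of the class number. Hence $\widetilde\rho$ is trivial, and the derivation kills all traces and determinants. It kills $X_l$ and $Y_l$ too, since $x_0(X_l)\neq x_0(Y_l)$.
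\end{proof}

\subsection{The proof of Theorem \ref{thm_linked}}

Suppose that the conclusion fails. For each of the finitely many $\pi$ contributing to $S(U,W)_{\rb}$, there is then a word $g_\pi$ in the $\gamma_i$ such that $\tr\rho_1(g_\pi)\neq\tr r(\pi)(g_\pi)$ in $\cO_1$. (If $\cO_1=k\llbracket T\rrbracket$, this holds because a large representation cannot have all its traces in $k$.) Choose $t_\pi\in P$ representing the trace of $g_\pi$, and put
\[d_N=\prod_\pi\big(t_\pi-\tr r(\pi)(g_\pi)\big)\prod_l(X_l-q_{v_l}Y_l)(Y_l-q_{v_l}X_l).\]
A form of level $U_0(Q_N)$ either comes from level $U$ or is Steinberg at some $v_l$. In both cases $d_N$ kills it. Thus $d_NM_N\subset(s)M_N$. The $d_N$ converge to an element $d$, and $x_1(d)\neq0$, while $x_1(s_i)=0$ for all $i$.

The map $x_1$ extends to the domain $A'[s_i/d]$, sending each $s_i/d$ to 0. Complete this ring at the maximal ideal determined by $x_1$. In the completion, $pJd$ is not a zero-divisor, so there is a point at which it does not vanish. This gives $y:A'\to\cO'$ with $y(J)\neq0$ and $|y(s_i)|<|y(d)|$ for all $i$. For large $N$ we have $|y(d_N)|=|y(d)|$, and Nakayama's lemma shows that $y(d)$ kills $M_N\otimes_{P,y}\cO'$. This contradicts Proposition \ref{prop_support}. \qed

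\section{Deduction of the main theorem}\label{sec_main}

\subsection{Some preliminary results}

We first explain how to make linking data. Suppose that for each $v\in S$, the restrictions of $\rho_0$ and $\rho_1$ to some open subgroup of $G_v$ are specializations of one lifting of determinant $\mu$, over a geometrically integral ring $R_v$. For $v|\infty$, let $R_v$ be the completion at $\rb(c_v)$ of the quadric of matrices of trace 0 and determinant $-1$. It is geometrically integral, since the quadric is normal over every $\cO'$, also for $p=2$. If $\rho_0,\rho_1$ are totally odd, put
\begin{equation}\label{eqn_A}
A=\big(\widehat{\textstyle\bigotimes}_{v\in S\cup S_\infty}R_v\big)\llbracket T\rrbracket,
\end{equation}
with $x_0(T)=0$ and $x_1(T)$ a uniformizer. This gives a linking datum over any soluble extension with sufficiently large completions at $S$.

Next we construct ordinary lifts. For odd $p$, results of this type were obtained by a different method in \cite{BLGG}.

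\begin{proposition}\label{prop_ordinary}
Let $\rb:G_F\to\GL_2(k)$ be absolutely irreducible and totally odd. Suppose that $\rb$ has soluble image or is automorphic. Then condition \textup{(b)} of Proposition \ref{prop_start} holds over a soluble extension.
\end{proposition}
\begin{proof}
Suppose first that the image is soluble. Then $\rb$ lifts to a totally odd representation with finite soluble image. For odd $p$ this is the Fong--Swan theorem. For $p=2$, $\rb$ is induced from a character of a quadratic extension $K/F$. Following Serre (see \cite{All}), we multiply its Teichm\"uller lift by a quadratic character with opposite signs at each pair of real places of $K$ over a place of $F$. By the Langlands--Tunnell theorem \cite{Tun}, the lift comes from a Hilbert newform of parallel weight 1. After a base change preserving the image, it has level prime to $p$, so it is ordinary. It lies in a Hida family \cite[Theorem 3]{Wil}, and we specialize to weight 2, as in \cite[Lemma 7.3]{Tho16}.

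Now suppose that $\rb$ is automorphic with insoluble image. After base change, $[F:\bQ]$ is even, $\det\rb=\eb^{-1}$, $\rb$ is unramified outside $p$, and $\rb,\eb$ are trivial at $S_p$. The idea is to force Steinberg forms into existence by means of tr\`es ramifi\'e extensions.

\emph{Step 1: a local component.} For $v|p$, let $\overline\tau_v=\mat1\ast01$, where $\ast$ is the Kummer character of a uniformizer. Crystalline points are Zariski dense in the generic fibre of the lifting ring of $\overline\tau_v$ with determinant $\epsilon^{-1}$ \cite{BIP2}, and the absolutely irreducible locus is open and non-empty \cite{BIP1}. So $\overline\tau_v$ has an irreducible crystalline lift $\tau_v=\mat abcd$ of determinant $\epsilon^{-1}$. It is non-ordinary, and its weights are regular because their sum is 1. Consider the representation
\begin{equation}\label{eqn_annulus}
\mat{a}{Xb}{Yc/\varpi}{d}\quad\text{over}\quad\cO\llbracket X,Y\rrbracket/(XY-\varpi).
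\end{equation}
It lifts the trivial representation, and its points are all isomorphic to $\tau_v$ over $\barqp$. So it factors through a component $R_v$ of the crystalline lifting ring, which we may take to be geometrically integral.

\emph{Step 2: an automorphic point on these components.} Consider the ring of totally odd deformations of $\rb$ of determinant $\epsilon^{-1}$ which are unramified outside $p$ and of type $R_v$ at each $v|p$. It has dimension at least 1, by the usual count of generators and relations; see \cite[Proposition 4.5]{KW}, which includes $p=2$ for insoluble image. Normalizing a 1-dimensional quotient gives a representation $\rho_1$ over $\cO_1=\cO$ or $k\llbracket T\rrbracket$. Its projective image is infinite: in the first case because the weights are regular, and in the second because traces generate the deformation ring. Being also insoluble, $\rho_1$ is large.

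Proposition \ref{prop_start}(c) gives, over a soluble extension, a large automorphic lift $\rho_0$ with the same weights and determinant, non-ordinary crystalline at $p$ and unramified elsewhere. After restriction to an open subgroup of $G_v$, all of $\Spec R_v$ maps to a single component of the crystalline lifting ring. By Theorem \ref{thm_local}, this component contains $\rho_0$ once the subgroup is small enough. So (\ref{eqn_A}) gives a linking datum. By Theorem \ref{thm_linked}, $\cO_1=\cO$ and $\rho_1$ is automorphic. By descent it is automorphic over $F$.

\emph{Step 3: Steinberg forms.} Now link $\rho_1$ to itself over $F$, using (\ref{eqn_A}) with $S=S_p$ and the rings $R_v$ of Step 1. Carry out the constructions of \S\ref{sec_along}. Only an $S_p$-split base change is needed, so the local fields above $p$ do not change. Let $m$ be the resulting number of places above $p$, and let $e$ be the rank of $W$.

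Choose $X_0\in\barqp$ with $|X_0|<1$ and $|X_0|^{(j+1)me}>|\varpi|$. There is a point of $A'$ at which each $r_v$, $v|p$, is conjugate to (\ref{eqn_annulus}) at $X=X_0$. As $A'$ is a domain, the points where $J$ does not vanish are dense in the $p$-adic topology. Choose such a point $y:A'\to\cO'$, congruent modulo $\varpi$ to the first one.

Let $K_v=F_v((-\varpi_v)^{1/(q_v-1)})$. This extension is tame, so $\overline\tau_v|_{G_{K_v}}$ is still tr\`es ramifi\'e. By Fontaine's ramification bound \cite{Fon}, it is not finite flat. Crystalline representations with weights in $\{0,1\}$ are dual to Barsotti--Tate representations \cite{Kis06}. So by \S\ref{sec_notation} there is $\eta_v\in\cO\llbracket G_{K_v}\rrbracket$ which kills all of them but does not kill $\overline\tau_v$. By (\ref{eqn_annulus}), the matrix $y(r_v(\eta_v))$ has an entry of absolute value at least $|X_0|$, and $y(\fm)$ contains an element of absolute value at least $|X_0|$. The image of $r_N$ spans a module containing $\fm^jM_2$. Hence, for large $N$, there are $g_v\in\Gamma_N$ and lifts $z_v\in P$ of $t_N(\eta_vg_v)$ with $|y(z_v)|\geq|X_0|^{j+1}$. Put $z=\prod_{v|p}z_v$, so that $|y(z^e)|>|\varpi|$.

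Let $U'\subset U_1(Q_N)$ be pro-$p$ Iwahori at $p$. By Chebotarev's theorem, $\prod_vt(\eta_vg_v)$ is a limit of unramified Hecke operators, so it acts compatibly on the localized spaces of level $U'$ in all weights. Suppose that each $\pi$ contributing to $S(U',\cO)_{\rb}$ is a principal series at some $v|p$. This principal series is tame, so $r(\pi)|_{G_{K_v}}$ is crystalline and is killed by $\eta_v$. Thus $z$ kills $S(U',\cO)_{\rb}$. As a $U'$-module, $W\otimes k$ is a successive extension of $e$ trivial characters, so $z^eM_N\subset\varpi M_N$. By Nakayama's lemma, $\varpi$ kills $M_N\otimes_{P,y}\cO'$. Proposition \ref{prop_support} rules this out for large $N$.

There is therefore a $\pi$ of weight 2, lifting $\rb$, which is a twist of Steinberg at every place above $p$. Then $r(\pi)$ is ordinary at those places.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm_main}
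Let $F$ be a totally real field, let $p$ be a prime, and let $\rho:G_F\to\GL_2(\barqp)$ be continuous, irreducible, almost everywhere unramified, totally odd, and de Rham of regular weight. If $\rb$ has soluble image or is automorphic, then $\rho$ is automorphic.
\end{theorem}
\begin{proof}
The projective image of $\rho$ is infinite, by regularity. So if $\rho$ is not large, it is induced from a de Rham character of a quadratic extension. This character comes from an algebraic Hecke character, and $\rho$ is automorphic by automorphic induction.

Suppose that $\rho$ is large. After base change it is semi-stable at every finite place. Let $\Sigma_{\mathrm{st}}$ be the set of places where $N\neq0$, and divide $S_p-\Sigma_{\mathrm{st}}$ according to whether $\rho$ is ordinary. By Proposition \ref{prop_ordinary}, condition (a) or (b) of Proposition \ref{prop_start} holds. After a further base change, we obtain a large $\rho_0=r(\pi_0)$ with the same residual representation, determinant and weights as $\rho_1=\rho$. It is of the same kind as $\rho_1$ at each place of $S=S_p\cup\Sigma_{\mathrm{st}}$, and both are unramified elsewhere. Enlarging $E$, we choose lattices with semi-simple reduction, and bases in which the two reductions are equal.

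For $v|p$, Theorem \ref{thm_local} supplies the ring $R_v$. For $v\in S-S_p$, both representations have the form $\mat{\chi}{\ast}{0}{\chi\epsilon^{-1}}$ on an open subgroup of $G_v$, with the same $\chi$. Interpolating the two cocycles linearly gives a family over $E\langle s\rangle$. As in Step 4 of \S\ref{sec_local}, we conjugate it and shrink the subgroup to get a map from the lifting ring to $\cO\langle s\rangle$. We let $R_v$ be the image of this map. Now (\ref{eqn_A}) is a linking datum over a soluble extension, and Theorem \ref{thm_linked} and soluble descent complete the proof.
\end{proof}

This proves Theorems \ref{thm_soluble} and \ref{thm_lifting}.

\subsection{Application to potential automorphy}

\begin{proof}[Proof of Corollary \ref{cor_potential}]
We use Taylor's method \cite{Tay02}. We can assume that $\rho$ is large. Let $F_1/F$ be the cyclic totally real extension cut out by $\eb\det\rb$. Choose a totally real field $M$ with a prime $\mathfrak p|p$ of residue field $k$, and a prime $\mathfrak l$ not dividing $6p$. Let $X/F_1$ be the moduli space of polarized Hilbert--Blumenthal abelian varieties $B$ for $\cO_M$, with symplectic isomorphisms
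\[B[\mathfrak p]\cong\rb^\vee,\qquad B[\mathfrak l]\cong\cO_M/\mathfrak l\oplus(\cO_M/\mathfrak l)(1).\]
It is smooth and geometrically connected. It has a point at each real place, given by $C\otimes\cO_M$ for a real elliptic curve $C$. (When $p=2$, choose $C$ so that complex conjugation is trivial on $C[2]$ exactly when it is trivial on $\rb$.) By Moret-Bailly's theorem, in the form \cite[Proposition 3.1.1]{BLGGT}, $X$ has a point $B$ over a totally real field $F'\supset F_1$ which is Galois over $F$.

The $\mathfrak l$-adic representation on $H^1(B)$ is absolutely irreducible, since algebraic characters of a totally real field have even weight. It is residually reducible, so it is automorphic by Theorem \ref{thm_main}. The $\mathfrak p$-adic representation is then automorphic too, and hence so is $\rb|_{G_{F'}}$. A second application of Theorem \ref{thm_main} shows that $\rho|_{G_{F'}}$ is automorphic.
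\end{proof}

\end{document}
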